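\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\dk}{\,\frac{dk}{(2\pi)^d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Gaussian random magnetic fields]{The sharp Lifshitz tail and Anderson localization\\ for Gaussian random magnetic fields}
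\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $(p+A)^2$ on $\R^d$, $d=2,3$, when the magnetic field is a centred stationary Gaussian field with a H\"older continuous, compactly supported covariance. For every such field we determine the logarithmic asymptotics of the Laplace transform of the integrated density of states $N$, including the constant. If the spectral density of the field decays like $|k|^{-q}$, this gives $\log N(E)\sim-c\,E^{-d/2-d/(q+2-d)}$ as $E\downarrow0$, with $c$ given by a variational problem. We also prove Anderson localization at low energy. It holds for every such field in the plane, and in three dimensions under a polarization condition that isotropic fields satisfy. The upper bound on $N$ adapts the block method with which Futakuchi determined the self-energy of the Pauli--Fierz model. Localization follows from this bound and from a Wegner estimate, based on the virial identity, that places no lower bound on the small-scale fluctuations of the field.
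\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
A spinless particle in a static magnetic field $B=\dd A$ has the Hamiltonian
\begin{equation}\label{eq:H}
 H=(p+A)^2\quad\text{on }L^2(\R^d),\qquad p=-i\nabla,\qquad d\in\{2,3\}.
\end{equation}
We take for $B$ a centred stationary Gaussian closed two-form. There is no electric potential. Let $N(E)$ be the integrated density of states and $\cL(t)=\int e^{-tE}\,dN(E)$ its Laplace transform. A state of small energy needs a large region in which the field is atypically weak. This raises two questions: how fast does $N(E)$ vanish as $E\downarrow0$, and are the states of small energy localized?

For random electric potentials, the standard approach to both questions uses that the energy increases with the potential. A magnetic field has no such monotonicity. For Gaussian fields, Ueki obtained Lifshitz tails in special examples \cite{Uek00}, and later upper bounds on the tail and localization for a class of planar fields \cite{Uek16}. To our knowledge, the order and the constant of the tail have not been determined for a general covariance, and localization has remained open in three dimensions and for general covariances in the plane. We answer both questions for fields with a finite range of dependence, under the conditions below.

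\subsection{Main results}
Let $\Gamma(x)=\E[B(x)\otimes B(0)]$. Throughout we assume:
\begin{itemize}
\item[(G)] $\Gamma$ is H\"older continuous, compactly supported and not identically zero.
\end{itemize}
Let $S(k)=\int e^{-ik\cdot x}\Gamma(x)\,dx$, let $W_kw=k\wedge w$, and let $P_\perp(k)$ be the projection onto $k^\perp$. Since $\dd B=0$, for $k\neq0$ there is a unique matrix $\Sigma(k)\ge0$ with $\Sigma(k)k=0$ and $S(k)=W_k\Sigma(k)W_k^*$. It is the spectral density of the potential in the Coulomb gauge. In the plane, $\Sigma(k)=|k|^{-2}S(k)P_\perp(k)$. Define
\begin{align}
 \Phi(\tau)&:=\frac12\int\tr\log\bigl(1+2\tau\Sigma(k)\bigr)\dk,\label{eq:Phi}\\
 \cF(t)&:=\inf\Bigl\{t\norm{\nabla\phi}^2+\int\Phi(t\phi^2)\,dx:\ 0\le\phi\in H^1(\R^d),\ \norm\phi_2=1\Bigr\}.\label{eq:F}
\end{align}

\begin{theorem}\label{thm:main}
Assume (G). As $t\to\infty$:

(a) (Lower bound.) $\log\cL(t)\ge-(1+o(1))\,\cF(t)$.

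(b) (Upper bound.) $\log\cL(t)\le-(1-o(1))\,\cF(t)$.
\end{theorem}

For $\theta\in[0,1)$ set
\begin{gather*}
 \gamma_\theta:=\inf\Bigl\{\norm{\nabla\varphi}^2+\int_{\{\varphi>0\}}\varphi^{2\theta}:\ 0\le\varphi\in H^1(\R^d),\ \norm\varphi_2=1\Bigr\},\\
 \kappa:=\frac{2\theta+d(1-\theta)}{2+d(1-\theta)},\qquad
 c_\theta:=\frac{1-\kappa}{\kappa}\,(\kappa\gamma_\theta)^{\frac d2+\frac1{1-\theta}}.
\end{gather*}

\begin{corollary}\label{cor:tail}
Assume (G) and let $E\downarrow0$.

(i) $E^{d/2}\log N(E)\to-\infty$.

(ii) Suppose that $\Phi$ is regularly varying at infinity with index $\theta\in[0,1)$, and define $\tau_E>0$ by $\Phi(\tau_E)=E\tau_E$. Then
\[
 \log N(E)=-(1+o(1))\,c_\theta\,E^{-d/2}\,\Phi(\tau_E).
\]
\end{corollary}

For example, suppose that $\Sigma(k)=(b+o(1))|k|^{-q-2}P_\perp(k)$ as $|k|\to\infty$, with $b>0$ and $q>d$. Then $\theta=d/(q+2)$ and the Lifshitz exponent is $\frac d2+\frac d{q+2-d}$. It is larger than the value $d/2$ familiar from Poisson potentials, and it depends on the smoothness of the field. For $d=3$ and $q=4$ the result reads
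\begin{equation}\label{eq:example}
 \log N(E)\sim-\frac{b\,x_1^3}{54\pi}\,E^{-5/2},
\end{equation}
where $x_1=4.4934\ldots$ is the first positive root of $\tan x=x$ (Appendix~\ref{app:const}).

For localization we need that the two polarizations in three dimensions have comparable strength:
\begin{itemize}
\item[(P)] there is $c>0$ such that $\Sigma(k)\ge c\,(\tr\Sigma(k))\,P_\perp(k)$ for all $k\ne0$.
\end{itemize}
This is automatic for $d=2$. For $d=3$ it holds if the law of $B$ is invariant under $O(3)$, and if $B$ is the curl of a stationary vector field with independent, identically distributed components.

\begin{theorem}\label{thm:loc}
Assume (G) and (P). There is $E_0>0$ such that, almost surely, $\spec H=[0,\infty)$, the spectrum in $[0,E_0]$ is pure point, and the eigenfunctions with eigenvalues in $[0,E_0]$ decay exponentially.
\end{theorem}

The strength of the field is arbitrary, and the covariance may be $C^\infty$.

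\subsection{Background}
Random magnetic fields arise in the theory of the half-filled Landau level \cite{HLR93}; see \cite{AMW94} for the physical discussion of localization. The spectrum and the density of states of \eqref{eq:H} were studied in \cite{Uek94}. Nakamura \cite{Nak00} proved Lifshitz upper bounds for bounded mixing fields, and \cite{Uek16} extends these bounds to Gaussian fields. For electric potentials, sharp constants go back to Donsker and Varadhan \cite{DV75}. The variational problems $\gamma_\theta$ occur in the work of Biskup and K\"onig \cite{BK01} on bounded potentials.

Localization has been proved for a lattice model with paired fluxes \cite{KNNN03} and for weak random vector potentials at the edges of spectral gaps \cite{GHK07}. Erd\H os and Hasler \cite{EH12} proved it for planar fields that stay away from zero and fluctuate on arbitrarily small scales. They bound the gradient of an eigenvalue from below by locating its current, and they obtain a Wegner estimate from second derivatives. Ueki \cite{Uek16} combined this with Gaussian integration by parts. We follow the same general plan, but use a different lower bound on the gradient.

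The method for Theorem~\ref{thm:main} comes from quantum electrodynamics. Lieb and Loss \cite{LL00} bounded the self-energy of an electron from above by product states, and Bach and Hach \cite{BH22} identified the associated functional. Futakuchi \cite{Fut26} proved the matching lower bound. His argument separates the modulus of the wave function from the magnetic coupling by multiplying the phase. It then bounds the magnetic energy on blocks by the gauge-projected field, and recovers the number of field modes in a block as the trace of a Gram matrix. We take these three steps from \cite{Fut26}. A determinant inequality replaces the Hardy inequality in field space used there. The non-concentration theorem of \cite{Fut26} is not needed, because we can work on blocks that are so small that the field is weak on most of them.

\subsection{Scope}
We treat only $d=2,3$ and covariances of compact support. White noise and fields with long-range correlations are not covered. Theorem~\ref{thm:loc} concerns low energies, and we do not prove dynamical localization. The Wegner estimate is proved for finite-volume operators with an auxiliary random potential at the boundary. This suffices for Theorem~\ref{thm:loc}, which is a statement about \eqref{eq:H} itself.

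\subsection{Organization}
Section~\ref{sec:strategy} explains the argument and Section~\ref{sec:model} fixes the setting. Theorem~\ref{thm:main}(a) is proved in Section~\ref{sec:lower}. The two inputs for part (b) are in Sections~\ref{sec:block} and~\ref{sec:neumann}, and they are combined in Section~\ref{sec:upper}. Sections~\ref{sec:wegner} and~\ref{sec:msa} prove Theorem~\ref{thm:loc}. Section~\ref{sec:remarks} discusses extensions, and the appendix evaluates constants.

\section{Strategy of the proof and heuristics}\label{sec:strategy}
Nothing in this section is used in the proofs.

\subsection{The computation for a real trial function}
The energy of a real function $\phi$ is $\norm{\nabla\phi}^2+\int\phi^2|A|^2$, which is quadratic in the field. The average of $\exp(-t\int\phi^2|A|^2)$ is therefore a determinant. For slowly varying $\phi$ it is close to $\exp(-\int\Phi(t\phi^2))$. Optimizing over $\phi$ gives \eqref{eq:F}.

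\subsection{The obstacle in the upper bound}
The true ground state is complex and depends on the field. Its phase can cancel part of $A$, and it may have vortices. The diamagnetic inequality removes the phase, but it discards the whole term $\int\phi^2|A|^2$. For a sharp constant, both terms of the energy must be kept in full.

\subsection{The three steps}
\emph{Step 1 (phase multiplication).} Multiplying the phase by a large integer $\nu$ splits off a fraction $1-\nu^{-2}$ of $\norm{\nabla|\psi|}^2$. What remains is a magnetic energy in the field $\nu B$.

\emph{Step 2 (small blocks).} Suppose that the cost per unit volume in \eqref{eq:F} is $\Phi$. Fields much larger than $\Phi^{1/2}$ are then too unlikely to occupy a noticeable volume. On blocks of side about $\Phi^{-1/4}$ the remaining fields have small flux. There the magnetic energy is bounded below by the square of the potential modulo gradients.

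\emph{Step 3 (determinant bound).} The Gaussian average of the block energies reproduces $\Phi$, up to an error $\Phi^{d/4}\log t$ per unit volume. For $d\le3$ this error is negligible, because the Fourier transform of a compactly supported covariance cannot decay exponentially.

\subsection{Localization}
The derivative of an eigenvalue with respect to the potential is twice the current $j$. For an eigenfunction that is small near the boundary, the virial identity gives $E\approx\ip{B}{x\wedge j}$. So $j$ has a definite overlap with the field itself, and this forces the eigenvalue to fluctuate. The other eigenvalues are moved by an auxiliary potential at the boundary.

\section{The model and the comparison functional}\label{sec:model}

\subsection{The field and the operator}
Constants $c,C>0$ depend only on the law of $B$, unless a subscript indicates otherwise. We write $\hat f(k)=\int e^{-ik\cdot x}f(x)\,dx$. Inner products are linear in the second argument, and $\dd^*$ is the adjoint of the exterior derivative $\dd$.

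Fix $\varrho$ such that $\Gamma(x)=0$ for $|x|_\infty\ge\varrho$. The restrictions of $B$ to sets at mutual $|\cdot|_\infty$-distance at least $\varrho$ are independent. The field has a locally H\"older continuous version. By Fernique's theorem, on a unit cube $Q$,
\begin{equation}\label{eq:tail}
 \Pp\bigl(\sup\nolimits_Q|B|>K\bigr)\le e^{-cK^2}\qquad\text{for large }K.
\end{equation}
The function $s:=\tr S=|k|^2\tr\Sigma$ is non-negative and integrable. It is bounded together with its derivatives, and it extends to an entire function of exponential type. Averaging $\int(1-\cos k\cdot x)s(k)\,dk\le C|x|^\alpha$ over $|x|\le1/K$ gives the first of the bounds
\begin{equation}\label{eq:s}
 \int_{|k|>K}s\,dk\le CK^{-\alpha}\quad(K\ge1),\qquad \int s^a\,dk<\infty\quad\text{for some }a\in(0,1).
\end{equation}
The second follows by H\"older's inequality on dyadic shells.

Let $\mu$ be a smooth radial probability density, supported in the unit ball, with $0\le\hat\mu\le1$. Put $\mu_h=h^{-d}\mu(\cdot/h)$, and let $G$ be the fundamental solution of $-\Delta$. By Newton's theorem $G-G*\mu_h$ vanishes for $|x|>h$. Set
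\begin{equation}\label{eq:split}
 A_h:=\dd^*\bigl((G-G*\mu_h)*B\bigr),\qquad B_h:=\mu_h*B,\qquad\text{so that}\quad B=\dd A_h+B_h .
\end{equation}
Both fields are stationary, of class $C^1$, and have range at most $\varrho+2h$. Their spectral densities are $(1-\hat\mu(hk))^2\Sigma(k)\le\Sigma(k)$ and $\hat\mu(hk)^2S(k)$.

The radial gauge of a closed two-form $F$ about $y$ is $\int_0^1\sigma\,\iota_{x-y}F(y+\sigma(x-y))\,d\sigma$. We let $A$ be $A_1$ plus the radial gauge of $B_1$ about $0$. Then $A\in C^1$ depends linearly on $B$, and $|A(x)|\le C(1+|x|)\sup_{|y|\le|x|+1}|B(y)|$. If $j\in L^2$ is real, compactly supported and divergence free, then $\int A\cdot j$ is a centred Gaussian variable with variance
\begin{equation}\label{eq:var}
 \ip j{\Sigma j}:=\int\hat j(k)^*\,\Sigma(k)\,\hat j(k)\dk .
\end{equation}
Indeed, a smooth $j$ is of the form $\dd^*F$ with $F$ smooth and compactly supported, and then $\int A\cdot j=\ip BF$. The general case follows by mollification.

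Write $D=p+A$. The operator $H$ is defined by the form $\norm{D\psi}^2$. Let $H_L$ be its Dirichlet restriction to the centred cube $\Lambda_L$ of side $L$, and $E_1(L)$ its lowest eigenvalue. Up to a gauge transformation, $H_L$ depends only on the field in $\Lambda_L$. The diamagnetic inequality $|e^{-H_L}\psi|\le e^{\Delta}|\psi|$ gives $\Tr e^{-H_L}\le L^d$; see \cite{CFKS87}. Let $n_L(E)$ count the eigenvalues of $H_L$ in $[0,E]$. By Dirichlet bracketing,
\[
 N(E):=\lim_{L\to\infty}L^{-d}\,\E\,n_L(E)=\sup_LL^{-d}\,\E\,n_L(E).
\]

\begin{lemma}[Reduction to a box]\label{lem:box}
For $L,t\ge1$ we have $\Pp(E_1(L)\le E)\le L^dN(E)$ and
\[
 L^{-d}\,\E e^{-tE_1(L)}\le\cL(t)\le2^de^{Ct/L^2}\,\E e^{-(t-1)E_1(L)} .
\]
\end{lemma}

\begin{proof}
The first two inequalities follow from $N\ge L^{-d}\E n_L$. For the last one, choose $\chi_m$ supported in $\Lambda_L+\frac L2m$, $m\in\Z^d$, with $\sum\chi_m^2=1$ and $\sum|\nabla\chi_m|^2\le CL^{-2}$. The map $\psi\mapsto(\chi_m\psi)_m$ is isometric. By the IMS formula it increases the energy by at most $CL^{-2}\norm\psi^2$. The min-max principle therefore gives $N(E)\le2^dL^{-d}\E n_L(E+CL^{-2})$. Take Laplace transforms and use $\Tr e^{-tH_L}\le L^de^{-(t-1)E_1(L)}$.
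\end{proof}

\subsection{Scaling}
The function $\Phi$ is increasing and strictly concave, and $\Phi(0)=0$.

\begin{lemma}[Growth of $\Phi$]\label{lem:growth}
We have $\Phi(\tau)\le C\tau^{3/4}$, and $\Phi(\tau)/(\log\tau)^{d+1}\to\infty$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
The first claim follows from $\log(1+x)\le Cx^{3/4}$. The integral $\int s^{3/4}|k|^{-3/2}dk$ is finite, by H\"older's inequality on $|k|>1$.

For almost every unit vector $\omega$, the function $z\mapsto s(z\omega)$ is entire of exponential type, bounded on $\R$ and not identically zero. Every such function satisfies $\int_\R|\log s(z\omega)|(1+z^2)^{-1}dz<\infty$ \cite[Chapter III]{Koo88}. Hence $\int_0^X|\log s(z\omega)|\,dz=o(X^2)$ as $X\to\infty$. Fix $M$ and put $X=M\log\tau$. Then the set of $z\in[0,X]$ with $s(z\omega)<\tau^{-1/2}$ has measure $o(X)$. By dominated convergence in $\omega$, for large $\tau$ we have $s\ge\tau^{-1/2}$ on at least half of the ball $|k|\le X$. At these points
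\[
 \tr\log(1+2\tau\Sigma)\ge\log(1+2\tau s/|k|^2)\ge\tfrac13\log\tau .
\]
Thus $\Phi(\tau)\ge cM^d(\log\tau)^{d+1}$ for large $\tau$, and $M$ is arbitrary.
\end{proof}

Given $t$, define $\tau$, the length $R$ and the speed $\Omega$ by
\begin{equation}\label{eq:scales}
 R^2=\frac{\tau}{\Phi(\tau)},\qquad t=\tau R^d,\qquad \Omega=\frac t{R^2}=R^d\Phi(\tau).
\end{equation}
This is possible in exactly one way, since $\tau/\Phi(\tau)$ is increasing. By Lemma~\ref{lem:growth} and $d\le3$, as $t\to\infty$,
\begin{equation}\label{eq:sep}
 c\tau^{1/8}\le R\le\tau^{1/2},\qquad R^d\,\Phi(\tau)^{d/4}\log t=o(\Omega).
\end{equation}

\subsection{The comparison functional}
Call $f:[0,\infty)\to[0,\infty)$ \emph{admissible} if it is concave and non-decreasing with $f(0)=0$ and $f(1)=1$. A jump at $0$ is allowed. Then $\min(y,1)\le f(y)\le\max(y,1)$. Put
\[
 J_f(\varphi):=\norm{\nabla\varphi}^2+\int f(\varphi^2),\qquad \gamma[f]:=\inf\{J_f(\varphi):\ \varphi\ge0,\ \norm\varphi_2=1\}.
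\]
The substitution $\phi=R^{-d/2}\varphi(\cdot/R)$ gives
\begin{equation}\label{eq:Fscaled}
 \cF(t)=\Omega\,\gamma[f_t],\qquad f_t(y):=\Phi(\tau y)/\Phi(\tau).
\end{equation}

\begin{lemma}\label{lem:functional}
(a) $c\le\gamma[f]\le C$ for all admissible $f$. In particular $c\Omega\le\cF(t)\le C\Omega$.

(b) For every $\eps>0$ there is $M$ with the following property. For every admissible $f$ there is a normalized, radial, non-increasing $\varphi$, with $0\le\varphi\le M$ and support in $\{|x|\le M\}$, such that $J_f(\varphi)\le\gamma[f]+\eps$.

(c) If $f_n$ and $f$ are admissible and $f_n\to f$ pointwise, then $\gamma[f_n]\to\gamma[f]$.
\end{lemma}

\begin{proof}
(a) For the upper bound use a fixed $\varphi\in C_c^\infty$. For the lower bound, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{eq:GN}
 \norm\varphi_4^4\le C\norm{\nabla\varphi}^d\qquad(\norm\varphi_2=1).
\end{equation}
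Hence $1\le\int\min(\varphi^2,1)+\norm\varphi_4^4\le J_f+CJ_f^{d/2}$.

(b) By concavity, $J_f(\lambda\varphi)\le\lambda^2J_f(\varphi)$ for $\lambda\ge1$. Given $\delta>0$, choose $\chi\in C_c^\infty$ with
\[
 0\le\chi\le1,\qquad |\operatorname{supp}\chi|\le(1+\delta)\norm\chi^2,\qquad \norm{\nabla\chi}^2\le\delta\norm\chi^2 .
\]
For an almost minimizer $\varphi$ put $\varphi_y=\chi(\cdot-y)\varphi$. Then $\int\norm{\varphi_y}^2dy=\norm\chi^2$ and $\int J_f(\varphi_y)\,dy\le\norm\chi^2((1+\delta)J_f(\varphi)+\delta)$. So some $\varphi_y$, after normalization, has energy at most $(1+\delta)J_f(\varphi)+\delta$. Symmetric decreasing rearrangement does not increase $J_f$. Finally, cutting the function at height $K$ does not increase $J_f$, and by \eqref{eq:GN} it removes a mass of at most $CK^{-2}$. Normalize again, with $\delta$ small and $K$ large.

(c) Apply (b) to $f$ and use dominated convergence. This gives $\limsup\gamma[f_n]\le\gamma[f]$. Conversely, apply (b) to each $f_n$. Along subsequences the resulting functions converge weakly in $H^1$, strongly in $L^2$ and almost everywhere. Since $f_n\to f$ locally uniformly on $(0,\infty)$, Fatou's lemma gives $\gamma[f]\le\liminf\gamma[f_n]+\eps$.
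\end{proof}

\section{The cost of a fixed density and the lower bound}\label{sec:lower}

\subsection{Periodization}
The next lemma uses the embedding of a finite-range covariance in a periodic one, a device familiar from the simulation of Gaussian fields.

\begin{lemma}\label{lem:period}
Let $Z$ be a continuous, centred, stationary Gaussian field with covariance $\Gamma_Z$ of range $\varrho_Z$ and spectral density $S_Z$. Let $\Gamma_{Z,Q}$ be its covariance operator on a cube $Q$ of side $\ell$. For non-decreasing $f$ with $f(0)=0$,
\[
 \Tr f(\Gamma_{Z,Q})\le(\ell+\varrho_Z)^d\int\tr f(S_Z(k))\dk .
\]
\end{lemma}

\begin{proof}
Put $\ell'=\ell+\varrho_Z$ and fix $\xi\in\R^d$. On a cube of side $\ell'$ containing $Q$, consider the operator with kernel $\sum_{n\in\Z^d}e^{-i\ell'\xi\cdot n}\Gamma_Z(x-y+\ell'n)$. Its eigenvalues are those of the matrices $S_Z(k)$ with $k\in\xi+\frac{2\pi}{\ell'}\Z^d$. For $x,y\in Q$ only the term $n=0$ is present, so its compression to $Q$ is $\Gamma_{Z,Q}$. By the min-max principle, $\Tr f(\Gamma_{Z,Q})\le\sum_k\tr f(S_Z(k))$. Average over $\xi$.
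\end{proof}

We apply this to $\E\exp(-T\int_Q|Z|^2)=\det(1+2T\Gamma_{Z,Q})^{-1/2}$. We also use that, for non-negative quadratic forms $q_i$ of finite mean in a centred Gaussian field,
\begin{equation}\label{eq:subadd}
 \E e^{-\sum_iq_i}\ge\prod_i\E e^{-q_i}.
\end{equation}
This is the inequality $\det(1+T_1+T_2)\le\det(1+T_1)\det(1+T_2)$ for positive trace class operators.

\subsection{Proof of Theorem~\ref{thm:main}(a)}
Fix $\eps>0$, and take $M$ and $\varphi$ from Lemma~\ref{lem:functional}(b) for $f_t$. Put $\phi=R^{-d/2}\varphi(\cdot/R)$, $L=2MR$ and $h=R^{1/2}$.

Let $A^\flat$ be the average over $y\in\Lambda_L$ of the radial gauges of $B_h$ about $y$. Then $\dd A^\flat=B_h$, and
\[
 \int_{\Lambda_L}|A^\flat|^2\le CL^2\int_{\Lambda_L}|B_h|^2 .
\]
To see this, apply Jensen's inequality and change variables in $x$ if $\sigma\ge\frac12$, and in $y$ otherwise.

We use the gauge $A_h+A^\flat$ and the real trial function $\phi$. Cover its support by a grid of cubes $Q$ of side $R^{3/4}$, and put $\tau_Q=(1+\eps)t\sup_Q\phi^2$. Since $t\phi^2L^2\le C_\eps\tau^2$, for large $t$ we obtain
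\[
 tE_1(L)\le t\norm{\nabla\phi}^2+\sum_Q\tau_Q\int_Q|A_h|^2+\tau^3\int_{\Lambda_L}|B_h|^2 .
\]
The range of $A_h$ is $o(R^{3/4})$. Hence \eqref{eq:subadd} and Lemma~\ref{lem:period} give
\[
 -\log\E e^{-tE_1(L)}\le t\norm{\nabla\phi}^2+(1+o(1))\sum_Q|Q|\Phi(\tau_Q)+CL^d\int\log\bigl(1+C\tau^3\hat\mu(hk)^2\bigr)dk .
\]
Since $\log(1+x)\le Cx^{1/24}$ and $\hat\mu$ is a Schwartz function, the last term is at most $CL^dh^{-d}\tau^{1/8}$. This is $o(\Omega)$ by \eqref{eq:sep}.

The sum over $Q$ is at most $(1+\eps)\Omega$ times an upper Riemann sum for $f_t(\varphi^2)$ with mesh $R^{-1/4}$. That function is radial and non-increasing, with height and support bounded in terms of $M$. So the Riemann sum exceeds the integral by at most $C_\eps R^{-1/4}$. Thus
\[
 -\log\E e^{-tE_1(L)}\le(1+\eps+o(1))\,\Omega\,(\gamma[f_t]+\eps).
\]
Now use Lemma~\ref{lem:box}, \eqref{eq:Fscaled} and $\log L=o(\Omega)$, and let $\eps\downarrow0$. \qed

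\section{A block bound for the Gaussian determinant}\label{sec:block}

For a cube $Q$, let $P_Q$ be the projection in $L^2(Q;\R^d)$ onto the orthogonal complement of $\nabla H^1(Q)$. The quantity
\[
 u_Q:=\norm{P_QA}^2_{L^2(Q)}
\]
is gauge invariant. We regard $\Sigma$ as a non-negative Fourier multiplier on $L^2(\R^d;\mathbb C^d)$.

\begin{lemma}[Determinant inequality]\label{lem:det}
Let $e_1,\dots,e_n$ be orthonormal vectors in the form domain of $\Sigma$. Let $Y=(\ip{e_i}{\Sigma e_j})_{ij}$ and $X=\operatorname{diag}(x_1,\dots,x_n)>0$. Then
\[
 \log\det(1+X^{-1}Y)\ge\sum_i\ip{e_i}{\log(1+\Sigma/x_i)\,e_i}.
\]
\end{lemma}

\begin{proof}
The Golden--Thompson inequality gives $\Tr e^{-v(X+Y)}\le\Tr e^{-vX}e^{-vY}$. Multiply by $e^{-uv}$ and integrate over $v>0$. This gives the first inequality in
\[
 \Tr(u+X+Y)^{-1}\le\sum_i\bigl[(u+x_i+Y)^{-1}\bigr]_{ii}\le\sum_i\ip{e_i}{(u+x_i+\Sigma)^{-1}e_i}.
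\]
The second follows from $\ip e{T^{-1}e}=\sup_w(2\operatorname{Re}\ip we-\ip w{Tw})$, by restricting $w$ to the span of the $e_i$. Insert the result in
\[
 \log\det(1+X^{-1}Y)=\int_0^\infty\bigl[\Tr(u+X)^{-1}-\Tr(u+X+Y)^{-1}\bigr]du .\qedhere
\]
\end{proof}

\begin{proposition}[Block bound]\label{prop:block}
Let $\eps\in(0,1)$. For every finite family of disjoint cubes $Q$ of side $r\le1$ and all $\tau_Q\ge0$,
\[
 -\log\E\exp\Bigl(-\sum_Q\tau_Qu_Q\Bigr)\ge\sum_Q|Q|\Bigl[(1-\eps)\Phi(\tau_Q)-C_\eps r^{-d}\log(2+\tau_Q)\Bigr].
\]
\end{proposition}

\begin{proof}
Let $\mathcal D_Q=\{\dd^*F:\ F\text{ a two-form in }C_c^\infty(Q)\}$. Choose real $e_{Q,i}\in\mathcal D_Q$ forming an orthonormal basis of its closure, and let $P^0_Q$ be the projection onto the complexified closure. Since $\mathcal D_Q\perp\nabla H^1(Q)$, we have $u_Q\ge\sum_i\ip A{e_{Q,i}}^2$.

Keep finitely many terms, and apply \eqref{eq:var} and Lemma~\ref{lem:det} with the values $x=1/(2\tau_Q)$, omitting cubes with $\tau_Q=0$. Then let the number of terms tend to infinity. By Parseval's identity, the left side of the claim is at least
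\begin{equation}\label{eq:gram}
 \frac12\sum_Q\int\sum_{l=1}^{d-1}\log\bigl(1+2\tau_Q\sigma_l(k)\bigr)\,\norm{P_Q^0(w_l(k)e^{ik\cdot x})}^2\dk .
\end{equation}
Here $\sigma_l(k)$ and $w_l(k)$ are the eigenvalues and unit eigenvectors of $\Sigma(k)$ on $k^\perp$.

We estimate the Gram trace in \eqref{eq:gram} by a cutoff; compare \cite[Corollary~6.7]{Fut26}. For a unit vector $w\perp k$ we have $we^{ik\cdot x}=\dd^*F$, where $F$ is a plane wave with $|F|=1/|k|$. Choose $\chi\in C_c^\infty(Q)$ with $\norm{1-\chi}^2_{L^2(Q)}\le\eps|Q|/4$ and $|\nabla\chi|\le C_\eps/r$. Then
\[
 \norm{we^{ik\cdot x}-\dd^*(\chi F)}_{L^2(Q)}\le\Bigl(\frac{\sqrt\eps}2+\frac{C_\eps}{r|k|}\Bigr)|Q|^{1/2}.
\]
So $\norm{P^0_Q(we^{ik\cdot x})}^2\ge(1-\eps)|Q|$ for $|k|\ge k_0:=C'_\eps/r$, where we take $C_\eps'\ge1$. Since $\Sigma(k)\le C|k|^{-2}$, the ball $|k|<k_0$ contributes at most $Ck_0^d\log(2+\tau_Q)$ to $\Phi(\tau_Q)$.
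\end{proof}

\section{The magnetic energy on small cubes}\label{sec:neumann}

The two lemmas of this section are deterministic. The first is \cite[Lemma~6.4]{Fut26}, and the second is a variant of \cite[Lemma~7.5]{Fut26}.

\begin{lemma}[Phase multiplication]\label{lem:phase}
Let $\psi\in H^1_{\rm loc}$ and $\nu\in\mathbb N$. Put $w=\psi^\nu/|\psi|^{\nu-1}$, with $w=0$ where $\psi=0$. Then $w\in H^1_{\rm loc}$, $|w|=|\psi|$, and almost everywhere
\[
 |(p+A)\psi|^2=(1-\nu^{-2})\,|\nabla|\psi||^2+\nu^{-2}\,|(p+\nu A)w|^2 .
\]
\end{lemma}

\begin{proof}
The map $z\mapsto z^\nu/|z|^{\nu-1}$ is Lipschitz, and smooth away from $0$. All terms vanish almost everywhere on $\{\psi=0\}$. Elsewhere $|(p+A)\psi|^2=|\nabla|\psi||^2+|j|^2/|\psi|^2$, where $j=\operatorname{Re}\bar\psi(p+A)\psi$. The chain rule gives $\operatorname{Re}\bar w(p+\nu A)w=\nu j$. Hence $|(p+\nu A)w|^2=|\nabla|\psi||^2+\nu^2|j|^2/|\psi|^2$, and the identity follows.
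\end{proof}

\begin{lemma}[Neumann bound for small flux]\label{lem:neumann}
There is $C_0$, depending only on $d$, with the following property. Let $Q$ be a cube of side $r$ and $A\in C^1(\bar Q)$, and suppose that $C_0r^2\sup_Q|\dd A|\le\eps<1$. Then
\[
 \int_Q|(p+A)w|^2\ge(1-\eps)^2\,\frac{\norm{P_QA}^2}{|Q|}\int_Q|w|^2\qquad\text{for all }w\in H^1(Q).
\]
\end{lemma}

\begin{proof}
Put $K=\sup_Q|\dd A|$ and $b=P_QA$. The radial gauge about the centre of $Q$ is bounded by $CrK$ and has the same projection $b$. Extend vector fields by reflection to the torus of side $2r$, with odd normal and even tangential components. Then $P_Q$ becomes the multiplier $P_\perp(k)$, which is bounded on $L^4$. Hence $\norm b_4\le Cr^{1+d/4}K$.

We have $A-b=\nabla\chi$ with $\nabla\chi\in L^4$. Since $H^1\subset L^4$, multiplication by $e^{i\chi}$ preserves $H^1(Q)$, so we may replace $A$ by $b$.

Let $\norm w=1$ and write $w=\bar w+f$, with $\bar w$ constant and $\int_Qf=0$. If $C_0$ is large, the Sobolev--Poincar\'e inequality gives $\norm{bf}\le Cr^2K\norm{\nabla f}\le\eps\norm{\nabla f}$, and also $\lambda:=\norm b^2/|Q|\le\pi^2/r^2$. As $b$ is orthogonal to gradients,
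\[
 \norm{pf+\bar wb}^2=\norm{\nabla f}^2+\lambda(1-\norm f^2)\ge\max\{\lambda,\norm{\nabla f}^2\}.
\]
Here we used the Poincar\'e inequality $\norm{\nabla f}^2\ge\pi^2r^{-2}\norm f^2$. Therefore
\[
 \norm{(p+b)w}\ge\norm{pf+\bar wb}-\eps\norm{\nabla f}\ge(1-\eps)\sqrt\lambda .\qedhere
\]
\end{proof}

\section{Proof of the upper bound}\label{sec:upper}

\subsection{Proof of Theorem~\ref{thm:main}(b)}
Fix a small $\eps>0$, and put $\nu=\lceil\eps^{-1/2}\rceil$ and $L=\lceil R/\eps\rceil$. We let $t\to\infty$ first. Constants written $C$ do not depend on $\eps$. Note that $L^d=o(\Omega)$.

\emph{Step 1 (large fields).} Put $K^2=M\Phi(\tau)$. Divide $\Lambda_L$ into unit cubes, and let $\mathcal B$ be the union of those on which $\sup|B|>K$. Any $n$ unit cubes contain at least $cn$ cubes on which the fields are independent. By \eqref{eq:tail}, if $M$ is large enough in terms of $\eps$, then for large $t$
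\begin{equation}\label{eq:bad}
 \Pp\bigl(|\mathcal B|>\eps^2R^d\bigr)\le2^{L^d}e^{-cM\eps^2\Omega}\le e^{-2\cF(t)} .
\end{equation}

\emph{Step 2 (a finite family of densities).} Divide the unit cubes into blocks $Q$ of side $r$, where $r^{-1}=\lceil(C_0\nu K/\eps)^{1/2}\rceil$. Then $r^{-d}\le C_\eps\Phi(\tau)^{d/4}$, so by \eqref{eq:sep}
\begin{equation}\label{eq:entropy}
 L^dr^{-d}\log t=o(\Omega).
\end{equation}
Let $\mathcal T$ consist of $0$ and the numbers $(1+\eps)^n\le t^2$ with integer $n\ge0$. For a family $\boldsymbol\tau=(\tau_Q)$ with values in $\mathcal T$, put
\[
 X(\boldsymbol\tau):=\sum_Q\bigl[\tau_Qu_Q-(1-\eps)|Q|\Phi(\tau_Q)\bigr].
\]
By \eqref{eq:entropy} there are $e^{o(\Omega)}$ such families. By Proposition~\ref{prop:block} and \eqref{eq:entropy},
\begin{equation}\label{eq:union}
 \E\max_{\boldsymbol\tau}e^{-X(\boldsymbol\tau)}\le\sum_{\boldsymbol\tau}\E e^{-X(\boldsymbol\tau)}\le e^{o(\Omega)} .
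\end{equation}

\emph{Step 3 (a bound for each configuration).} Suppose that $|\mathcal B|\le\eps^2R^d$. Let $\psi$ be a normalized ground state of $H_L$. Put $\phi=|\psi|$ and $\rho_Q=|Q|^{-1}\int_Q\phi^2$, so that $\rho_Q\le r^{-d}\le t$.

For $Q\subset\mathcal B$ let $\tau_Q=0$. For the other blocks let $\tau_Q$ be the largest element of $\mathcal T$ not exceeding $(1-\eps)^2(t-1)\rho_Q$. Apply Lemma~\ref{lem:phase}, and then Lemma~\ref{lem:neumann} with the potential $\nu A$ on each block outside $\mathcal B$. This gives
\begin{equation}\label{eq:config}
 (t-1)E_1(L)\ge(1-2\eps)\,t\norm{\nabla\phi}^2+\sum_Q\tau_Qu_Q .
\end{equation}
Outside $\mathcal B$, concavity gives $\Phi(\tau_Q)\ge(1-4\eps)\Phi(t\rho_Q)-\Phi(1)$. Jensen's inequality gives $|Q|\Phi(t\rho_Q)\ge\int_Q\Phi(t\phi^2)$. On $\mathcal B$ we use $\Phi(t\phi^2)\le\Phi(\tau)(1+R^d\phi^2)$ and \eqref{eq:GN}:
\[
 \int_{\mathcal B}\Phi(t\phi^2)\le\eps^2\Omega+\Omega\,|\mathcal B|^{1/2}\norm\phi_4^2
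 \le\eps^2\Omega+C\eps\,\Omega\,(R\norm{\nabla\phi})^{d/2}
 \le C\eps\bigl(\Omega+t\norm{\nabla\phi}^2\bigr).
\]
Inserting these bounds in \eqref{eq:config}, we find
\begin{align*}
 (t-1)E_1(L)&\ge(1-C\eps)\Bigl[t\norm{\nabla\phi}^2+\int\Phi(t\phi^2)\Bigr]-C\eps\Omega+X(\boldsymbol\tau)\\
 &\ge\cF(t)-C\eps\Omega+X(\boldsymbol\tau).
\end{align*}

\emph{Step 4 (conclusion).} By \eqref{eq:bad} and \eqref{eq:union},
\[
 \E e^{-(t-1)E_1(L)}\le e^{-2\cF(t)}+e^{-\cF(t)+C\eps\Omega+o(\Omega)} .
\]
In Lemma~\ref{lem:box} we have $t/L^2\le\eps^2\Omega$. Since $\cF(t)\ge c\Omega$, letting $\eps\downarrow0$ proves the claim. \qed

\subsection{Proof of Corollary~\ref{cor:tail}}
(i) By \eqref{eq:scales}, $\Omega=t^{d/(d+2)}\Phi(\tau)^{2/(d+2)}$. Use $N(E)\le e^{tE}\cL(t)$ with $t=E^{-(d+2)/2}$.

(ii) This is de Bruijn's Tauberian argument \cite[Section~4.12]{BGT87}. We have $f_t(y)\to y^\theta$ for $y>0$, so $\cF(t)\sim\gamma_\theta\Omega$ by Lemma~\ref{lem:functional}(c). By \eqref{eq:scales}, $\Omega$ is a regularly varying function of $t$ with index $\kappa\in(0,1)$. Hence, for each $\lambda>0$,
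\begin{equation}\label{eq:RV}
 \log\cL(\lambda t)\sim-\lambda^\kappa\gamma_\theta\Omega .
\end{equation}
Put $E(t)=\kappa\gamma_\theta/R^2$, so that $tE(t)=\kappa\gamma_\theta\Omega$. Then $\log N(E(t))\le-(1-\kappa+o(1))\gamma_\theta\Omega$.

For the converse, fix $\delta>0$ and consider the probability measure $e^{-tE}dN(E)/\cL(t)$. Chebyshev's inequality and \eqref{eq:RV}, with $\lambda$ close to $1$ on either side, show that its mass outside $|E/E(t)-1|\le\delta$ tends to zero. Therefore $N((1+\delta)E(t))\ge\frac12e^{(1-\delta)tE(t)}\cL(t)$ for large $t$. Since $\Omega$ is also a regularly varying function of $E(t)$, we may let $\delta\downarrow0$. With $E=E(t)$ we obtain
\[
 -\log N(E)\sim(1-\kappa)\gamma_\theta R^d\Phi(\tau).
\]
Finally, $R^2=\kappa\gamma_\theta/E$ and $\Phi(\tau)/\tau=E/(\kappa\gamma_\theta)$. The latter gives $\Phi(\tau)\sim(\kappa\gamma_\theta)^{\theta/(1-\theta)}\Phi(\tau_E)$. \qed

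\section{A Wegner estimate}\label{sec:wegner}

\subsection{Statement}
Let $V$ be the indicator function of the points of $\Lambda_L$ within distance $1$ of its boundary. Let $\zeta$ be uniformly distributed on $[0,1]$ and independent of $B$. Put $H^\zeta_L=H_L+\zeta V$.

\begin{theorem}\label{thm:wegner}
Assume (G) and (P). There are $b,\sigma>0$ such that, for all $L\ge4$, $E\le2$ and $0<\eta\le1$,
\[
 \Pp\bigl(\dist(E,\spec H_L^\zeta)\le\eta\bigr)\le CL^b\eta^\sigma .
\]
\end{theorem}

The operator $H_L^\zeta$ has at most $n_0=CL^d$ eigenvalues in $[0,3]$. For a normalized eigenfunction $\psi$, extended by zero, put
\[
 j=\operatorname{Re}\bar\psi D\psi,\qquad v=\ip j{\Sigma j},\qquad m=\norm{V\psi}^2 .
\]
Testing the equation with $f\psi$, for real smooth $f$, shows that $\operatorname{div}j=0$ on $\R^d$. If the eigenvalue is at most $3$, the diamagnetic inequality gives $\norm\psi_\infty\le C$. In that case
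\begin{equation}\label{eq:j}
 \norm j_1+\norm j_2\le C .
\end{equation}
We also use Caccioppoli's inequality. If $(D^2+\zeta V)\psi=E\psi$ near the support of a real cutoff $\chi$, and $E\ge0$, then
\begin{equation}\label{eq:cacc}
 \norm{\chi D\psi}^2\le2E\norm{\chi\psi}^2+4\norm{|\nabla\chi|\psi}^2 .
\end{equation}

\subsection{The virial identity and the size of the current}
The commutator computation in the next proof is the usual magnetic virial identity; see \cite[Chapter~6]{CFKS87}.

\begin{lemma}\label{lem:virial}
A normalized eigenfunction of $H^\zeta_L$ with eigenvalue $E\le3$ satisfies
\[
 E\le|\ip B{x\wedge j}|+CL\bigl(1+\norm B_{L^\infty(\Lambda_L)}\bigr)\sqrt m .
\]
\end{lemma}

\begin{proof}
The operator $X=x\cdot D-\frac{id}2$ is symmetric, and $i[D_l,X]=D_l+\sum_nB_{ln}x_n$. Hence, for $u\in C_c^\infty$ and by density for compactly supported $u\in H^2$,
\begin{equation}\label{eq:virial}
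 \operatorname{Im}\ip{D^2u}{Xu}=-\norm{Du}^2+\ip B{x\wedge\operatorname{Re}\bar uDu}.
\end{equation}
Choose a smooth $0\le\chi\le1$ whose first two derivatives are bounded by $C$. Let it vanish within distance $\frac13$ of $\partial\Lambda_L$ and equal $1$ in $\Lambda_L$ at distance more than $\frac23$. Put $u=\chi\psi$. Then $u\in H^2$ by interior regularity, and
\[
 D^2u=Eu+w,\qquad w=-\zeta Vu-2i\nabla\chi\cdot D\psi-(\Delta\chi)\psi .
\]
By \eqref{eq:cacc}, $\norm w\le C\sqrt m$. Since $\ip u{Xu}$ is real and $\norm{Xu}\le CL$, the left side of \eqref{eq:virial} is at most $CL\sqrt m$ in modulus. Moreover $\norm{Du}^2=E\norm u^2+\operatorname{Re}\ip uw\ge E-C\sqrt m$. Finally $\operatorname{Re}\bar uDu=\chi^2j$, and $\norm{(1-\chi^2)j}_1\le C\sqrt m$.
\end{proof}

\begin{lemma}\label{lem:current}
There are $c_1\in(0,\frac12]$ and a random variable $Z\ge1$ with $\E Z^2\le CL^d$ such that every normalized eigenfunction of $H_L^\zeta$ with eigenvalue $E\le3$ satisfies
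\[
 E\le CLZ\,(v+m)^{c_1}.
\]
\end{lemma}

\begin{proof}
We may assume that $v+m\le1$.

(1) By (P) and $k\cdot\hat j=0$ we have $\int s|k|^{-2}|\hat j|^2dk\le Cv$. Split the integral $\int s|\hat j|^2$ at $|k|=K\ge1$. By \eqref{eq:s} and \eqref{eq:j} it is at most $CK^2v+CK^{-\alpha}$. Optimizing $K$ gives
\[
 \int s|\hat j|^2dk\le Cv^{\alpha/(2+\alpha)} .
\]

(2) Since $s\ge0$ has bounded second derivatives, $|\nabla s|\le C\sqrt s$. An integration by parts and \eqref{eq:j} give
\[
 \int s|\nabla\hat j|^2dk\le C\Bigl(\int s|\hat j|^2dk\Bigr)^{1/2}\bigl(\norm{\Delta\hat j}+\norm{\nabla\hat j}\bigr)\le CL^2v^{\alpha/(4+2\alpha)} .
\]
Let $\Gamma_L$ be the covariance operator of $B$ on $\Lambda_L$, and put $F=x\wedge j$. Since $|\hat F|\le C|\nabla\hat j|$, it follows that $\ip F{\Gamma_LF}\le CL^2v^{\alpha/(4+2\alpha)}$. Also $\norm F\le CL$.

(3) Expand $B=\sum_n\sqrt{\lambda_n}\,\xi_ne_n$ on $\Lambda_L$. Here $\lambda_n$ and $e_n$ are the positive eigenvalues and the eigenvectors of $\Gamma_L$, and the $\xi_n$ are standard Gaussians. With $a$ from \eqref{eq:s}, put $Y^2=\sum\lambda_n^a\xi_n^2$. By Lemma~\ref{lem:period}, $\E Y^2=\Tr\Gamma_L^a\le CL^d$. The Cauchy--Schwarz and H\"older inequalities give
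\[
 |\ip BF|\le Y\Bigl(\sum_n\lambda_n^{1-a}\ip{e_n}F^2\Bigr)^{1/2}\le Y\ip F{\Gamma_LF}^{(1-a)/2}\norm F^a\le CLYv^{c_1},
\]
for a suitable $c_1\in(0,\frac12]$. Apply Lemma~\ref{lem:virial} and take $Z=1+Y+\norm B_{L^\infty(\Lambda_L)}$.
\end{proof}

\subsection{Averaging}
Let $E_1\le E_2\le\dots$ be the eigenvalues of $H^\zeta_L$. Choose normalized eigenfunctions measurably in $(B,\zeta)$, and let $j_n,v_n,m_n$ be the associated quantities. In the next lemma, the use of second derivatives follows \cite{EH12}. The rotation of the Gaussian field is the device of Maurey and Pisier \cite{Pis86}.

\begin{lemma}\label{lem:average}
For every interval $I\subset(-\infty,3]$,
\[
 \E\sum_n\mathbf 1_I(E_n)(v_n+m_n)\le CL^{3d+2}|I| .
\]
\end{lemma}

\begin{proof}
Only $n\le n_0$ contribute. We use Rellich's theorem for real analytic families of forms with compact resolvent \cite[Chapter~VII]{Kat76}. It implies that each ordered eigenvalue is continuous and piecewise analytic in the parameter. It also implies that, outside a discrete set of parameters, the derivative of the eigenvalue equals the derivative of the form in any normalized eigenvector.

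In particular $\partial_\zeta E_n=m_n\ge0$ for almost every $\zeta$. Hence $\int_0^1\mathbf 1_I(E_n)m_n\,d\zeta\le|I|$.

Now fix $\zeta$. Let $\tilde B$ be an independent copy of $B$, with potential $\tilde A$, and put $A_\vartheta=A\cos\vartheta+\tilde A\sin\vartheta$. For each $\vartheta$ the pair $(A_\vartheta,\partial_\vartheta A_\vartheta)$ has the law of $(A,\tilde A)$. Let $E_n(\vartheta)$ be the eigenvalues for the potential $A_\vartheta$. For almost every $\vartheta$ we have $E_n'=2\int\partial_\vartheta A_\vartheta\cdot j_n$, where $j_n$ depends only on $A_\vartheta$. So by \eqref{eq:var},
\begin{equation}\label{eq:rotate}
 4\,\E\,\mathbf 1_I(E_n)v_n=\frac1{2\pi}\,\E\int_0^{2\pi}\mathbf 1_I(E_n(\vartheta))\,E_n'(\vartheta)^2\,d\vartheta .
\end{equation}
Let $f(E)=\int_{-\infty}^E\mathbf 1_I$, so that $0\le f\le|I|$. Integration by parts on the circle turns the last integral into $-\int f(E_n)\,dE_n'$. It is therefore at most $|I|$ times the total variation of $E_n'$.

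To bound this variation, put $\mathfrak a=\sup_{\Lambda_L}|A|+\sup_{\Lambda_L}|\tilde A|$, so that $\E\mathfrak a^2\le CL^{d+2}$. Comparison with the Dirichlet Laplacian gives $E_n(\vartheta)\le C(n+\mathfrak a^2)$. Hence $T_n=E_1+\dots+E_n$ is the minimum of the total energy over orthonormal families $\psi_1,\dots,\psi_n\in H_0^1$ with $\norm{\nabla\psi_i}^2\le C(n+\mathfrak a^2)$. For each such family, the second derivative of the total energy in $\vartheta$ is at most $K_n:=Cn(n+\mathfrak a^2)$. Thus $T_n-K_n\vartheta^2/2$ is concave. As $T_n$ is periodic, the total variation of $T_n'$ is at most $4\pi K_n$. That of $E_n'=T_n'-T_{n-1}'$ is then at most $8\pi K_n$. Insert this in \eqref{eq:rotate} and sum over $n\le n_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wegner}}
Let $I=[E-\eta,E+\eta]$ and $\delta\in(0,1]$. By Lemma~\ref{lem:box} and Corollary~\ref{cor:tail}(i), $\Pp(E_1\le\delta)\le L^dN(\delta)\le CL^d\delta^2$. Also $\Pp(Z>1/\delta)\le CL^d\delta^2$. Outside these two events, Lemma~\ref{lem:current} gives $v_n+m_n\ge(\delta^2/(CL))^{1/c_1}$ whenever $E_n\in I$. By Lemma~\ref{lem:average} and Markov's inequality,
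\[
 \Pp(I\cap\spec H^\zeta_L\ne\emptyset)\le CL^d\delta^2+CL^{3d+2+1/c_1}\,\delta^{-2/c_1}\eta .
\]
Choose $\delta=\eta^{c_1/4}$. \qed

\section{Proof of localization}\label{sec:msa}

We use the multiscale analysis of Fr\"ohlich and Spencer \cite{FS83}, in the form given by von Dreifus and Klein \cite{DK89}, together with the radial iteration of \cite{CS14}. We include the details, because our finite-volume operators contain the variable $\zeta$.

\subsection{Setting}
Distances between lattice points are measured in $|\cdot|_\infty$. For $x\in\Z^d$ and an integer $r$, let $\Lambda(x,r)$ be the open cube of side $2r+1$ centred at $x$. Let $H^\zeta_{x,r}$ be the operator of Section~\ref{sec:wegner} on this cube. Theorem~\ref{thm:wegner} applies to it by stationarity and gauge invariance.

A \emph{solution} on a cube is a function $\psi\in L^2\cap H^2_{\rm loc}$ with $D^2\psi=E\psi$ there. Let $\psi[y]$ be its $L^2$ norm on the unit cube centred at $y\in\Z^d$, and put $\psi[x,r]=\max_{|y-x|\le r}\psi[y]$.

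Suppose that $0\le E\le1$, $r\ge5$ and $\dist(E,\spec H^\zeta_{x,r})>\eta$, with $\eta\le1$. Then every solution on $\Lambda(x,r)$ satisfies
\begin{equation}\label{eq:NR}
 \psi[x,r]\le C\eta^{-1}r^d\max_{r-3\le|y-x|\le r}\psi[y].
\end{equation}
To prove this, take a smooth $\chi$ that equals $1$ on $\Lambda(x,r-3)$ and is supported in $\Lambda(x,r-2)$. Since $V\chi=0$, we have $(H^\zeta_{x,r}-E)\chi\psi=[D^2,\chi]\psi$. Now apply \eqref{eq:cacc}.

Let $L_0$ be a large integer, and set
\[
 L_{k+1}=\lfloor L_k^{3/2}\rfloor,\qquad g_0=L_0^{-1/4},\qquad g_{k+1}=g_k(1-L_k^{-1/3}),\qquad E_0=g_0/2 .
\]
For large $L_0$ we have $g_k\ge g_0/2$ for all $k$. Call $x$ \emph{$(k,E)$-good} if every solution on $\Lambda(x,L_k)$ satisfies $\psi[x]\le e^{-g_kL_k}\psi[x,L_k]$, and \emph{$(k,E)$-bad} otherwise. This property depends only on the field in $\Lambda(x,L_k)$. The events below are projections of Borel sets, so they are measurable after completion.

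\begin{proposition}\label{prop:msa}
If $L_0$ is large, then for all $k\ge0$ and $|x-y|\ge3L_k$,
\[
 \Pp\bigl(\text{for some $E\in[0,E_0]$, both $x$ and $y$ are $(k,E)$-bad}\bigr)\le L_k^{-13d}.
\]
\end{proposition}

\begin{proof}
\emph{The initial scale.} Let $\lambda$ be the lowest Dirichlet eigenvalue on $\Lambda(x,L_0)$. By Lemma~\ref{lem:box} and Corollary~\ref{cor:tail}(i), $\Pp(\lambda\le g_0)\le L_0^{-13d}$. Suppose that $\lambda>g_0$, and let $\psi$ be a solution with $E\le E_0$. For real Lipschitz $h$ with compact support in the cube,
\[
 (\lambda-E)\norm{h\psi}^2\le\norm{D(h\psi)}^2-E\norm{h\psi}^2=\norm{|\nabla h|\psi}^2 .
\]
Take $h=\chi\exp(-\frac14\sqrt{g_0}\,|\cdot-x|)$, with the Euclidean norm and with $\chi$ as above for $r=L_0$. The term in which the derivative falls on the exponential can be absorbed on the left. We obtain
\[
 \psi[x]\le CL_0^d\exp(-\tfrac14L_0^{7/8})\,\psi[x,L_0].
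\]
Since $g_0L_0=L_0^{3/4}$, the point $x$ is $(0,E)$-good.

\emph{The induction step.} Write $\ell=L_k$ and $L=L_{k+1}$. Put $\eta=L^{-q_0}$, with a constant $q_0$ fixed below. Let $\mathcal A_x$ be the event that, for some $E\in[0,E_0]$, the cube $\Lambda(x,L)$ contains four $(k,E)$-bad points at mutual distance at least $3\ell$. Group the four points into two pairs. By independence and the induction hypothesis,
\[
 \Pp(\mathcal A_x)\le(2L+1)^{4d}\ell^{-26d}\le\tfrac13L^{-13d}.
\]
Suppose that $\mathcal A_x$ does not occur, and fix $E\in[0,E_0]$. Suppose also that $\dist(E,\spec H^\zeta_{x,r})>\eta$ for all multiples $r$ of $\ell$ with $\ell\le r\le L-\ell$. We claim that $x$ is $(k+1,E)$-good.

All $(k,E)$-bad points of $\Lambda(x,L)$ lie within distance $3\ell$ of at most three points. So for all but $24$ of these $r$, the shell in \eqref{eq:NR} consists of $(k,E)$-good points. For such $r$, every solution on $\Lambda(x,L)$ satisfies
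\[
 \psi[x,r]\le C\eta^{-1}L^de^{-g_k\ell}\,\psi[x,r+\ell].
\]
We have $g_k\ell\ge\frac12\ell^{3/4}$, while $\log(C\eta^{-1}L^d)\le C\log\ell$. Apply the last inequality at least $L/\ell-26$ times, and use the monotonicity of $\psi[x,r]$ for the other radii. This gives
\[
 \psi[x]\le e^{-g_kL(1-C\ell^{-1/2})}\psi[x,L]\le e^{-g_{k+1}L}\psi[x,L],
\]
which is the claim.

Now let $|x-y|\ge3L$, and use independent variables $\zeta$ and $\zeta'$ for the cubes around $x$ and $y$. Suppose that both points are $(k+1,E)$-bad and that neither $\mathcal A_x$ nor $\mathcal A_y$ occurs. Then, for some $r,r'\le L$, an eigenvalue of $H^\zeta_{x,r}$ in $[0,2]$ lies within $2\eta$ of $\spec H^{\zeta'}_{y,r'}$. These two operators have independent spectra. Conditioning on the first and using Theorem~\ref{thm:wegner}, we bound the probability by $CL^{2+d+b}\eta^\sigma$. If $q_0=(14d+b+3)/\sigma$, this is at most $\frac13L^{-13d}$ for large $L_0$.
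\end{proof}

\subsection{Proof of Theorem~\ref{thm:loc}}
For all $L$ and $\delta>0$, the event $\sup_{\Lambda_L}|B|<\delta$ has positive probability. By independence it occurs almost surely on some translate of $\Lambda_L$. Take truncated plane waves on such cubes, in the radial gauge, with $L\to\infty$ and $\delta L\to0$. The quadratic form version of Weyl's criterion then gives $\spec H=[0,\infty)$.

By Proposition~\ref{prop:msa} and the Borel--Cantelli lemma, the following holds almost surely. For every $x\in\Z^d$, all sufficiently large $k$ and all $E\in[0,E_0]$, either $x$ is $(k,E)$-good, or all $y$ with $3L_k\le|y-x|\le9L_{k+1}$ are $(k,E)$-good.

Let $\psi\ne0$ solve $D^2\psi=E\psi$ on $\R^d$, with $E\in[0,E_0]$ and $\psi[y]$ polynomially bounded. Choose $x$ with $\psi[x]>0$. Then $x$ is $(k,E)$-bad for all large $k$, so the second alternative holds. For $6L_k\le|y-x|<6L_{k+1}$, we can apply the defining inequality of a good point $\lfloor|y-x|/(2L_k)\rfloor$ times, starting from $y$. This gives, for some $n$,
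\[
 \psi[y]\le C_\psi(1+|y|)^ne^{-g_0|y-x|/6}.
\]
So $\psi$ decays exponentially. By \eqref{eq:cacc} it is an eigenfunction of $H$.

By the diamagnetic inequality, $(1+|x|)^{-d}e^{-H}$ is a Hilbert--Schmidt operator. The generalized eigenfunction expansion \cite{PSW89} then provides, for spectrally almost every $E$, a non-zero distributional solution with $(1+|x|)^{-d}\psi\in L^2$. It lies in $H^2_{\rm loc}$, since $A\in C^1$. Thus the spectral measure on $[0,E_0]$ is carried by the countable set of eigenvalues. Every eigenfunction is itself polynomially bounded, so those with eigenvalue in $[0,E_0]$ decay exponentially. \qed

\section{Remarks and extensions}\label{sec:remarks}

\subsection{Dimension}
The essential use of $d\le3$ is in \eqref{eq:entropy}. For $d\ge4$, blocks on which the flux is small are too small for Proposition~\ref{prop:block}. A Neumann bound that also covers strong fields, such as \cite[Proposition~7.9]{Fut26} in three dimensions, seems to be the natural substitute. We have not carried this out.

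\subsection{Other covariances}
Proposition~\ref{prop:block} does not use the finite range of the field. We expect Theorem~\ref{thm:main} to hold also for band-limited fields and for the covariance $e^{-|x|^2}$ in the plane. For these fields the second part of Lemma~\ref{lem:growth} fails, and we make no claim about them.

\subsection{Higher energies}
The proof of Theorem~\ref{thm:wegner} applies in any bounded energy interval. The restriction to low energies in Theorem~\ref{thm:loc} comes only from the initial scale in Proposition~\ref{prop:msa}.

\appendix
\section{The leading constant}\label{app:const}

\subsection{Slow variation}
Let $\omega_d$ be the volume of the unit ball and $\lambda_d$ its lowest Dirichlet eigenvalue. The Faber--Krahn inequality gives $\gamma_0=\min_r(\lambda_dr^{-2}+\omega_dr^d)$. Hence $c_0=\omega_d\lambda_d^{d/2}$, which is the constant associated with \cite{DV75}.

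\subsection{Power laws}
Suppose that $\Sigma(k)=(b+o(1))|k|^{-q-2}P_\perp(k)$ as $|k|\to\infty$, with $q>d$. Such fields exist under (G) and (P). One may take a potential with independent components, whose covariance is a smooth, compactly supported, positive definite function times the inverse Fourier transform of $(1+|k|^2)^{-(q+2)/2}$.

Put $\theta=d/(q+2)$. Bounded sets of $k$ contribute $O(\log\tau)$ to $\Phi$, and $\int_0^\infty\log(1+u^{-1/\theta})\,du=\pi/\sin\pi\theta$. Therefore
\[
 \Phi(\tau)\sim\beta\tau^\theta,\qquad \beta=\frac{(d-1)\,\pi\,\omega_d\,(2b)^\theta}{2(2\pi)^d\sin\pi\theta}.
\]
Corollary~\ref{cor:tail}(ii) becomes
\[
 \log N(E)\sim-c_\theta\,\beta^{1/(1-\theta)}\,E^{-\frac d2-\frac d{q+2-d}} .
\]
For $d=3$ and $q=4$ we have $\theta=\frac12$, $\kappa=\frac57$ and $\beta^2=b/(18\pi^2)$. In this case $\gamma_{1/2}$ is determined by the sharp Nash inequality of Carlen and Loss \cite{CL93}. By \cite[Appendix~B]{Fut26},
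\[
 \inf_{\norm\varphi_2=1}\Bigl\{\tfrac12\norm{\nabla\varphi}^2+\norm\varphi_1\Bigr\}=\frac73\Bigl(\frac3{10}\Bigr)^{3/7}\Bigl(\frac{3\pi}{10}\Bigr)^{2/7}x_1^{6/7}.
\]
By scaling, $\gamma_{1/2}$ is $2^{3/7}$ times this number. Hence $c_{1/2}=\frac25(\frac57\gamma_{1/2})^{7/2}=\frac\pi3x_1^3$, which gives \eqref{eq:example}.

\end{document}
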